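# The Airy formula for ABJM theory and sharp Weyl laws for quantized mirror curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectured Airy asymptotics of the ABJM partition function at every fixed level, including the constant factor and an exponentially small error. We prove the same form of asymptotics for every quantized mirror curve with positive coefficients whose Newton polygon surrounds the origin, and we locate its eigenvalues up to exponentially small errors. For Fermi gases $e^{-U/2}e^{-T}e^{-U/2}$ we obtain a closed formula of strong Szegő type for the constant. It also yields the constant conjectured for local $\mathbb P^2$.

## 1. Introduction

On $L^2(\mathbb R)$ let $\hat w=(\hat x,\hat p)$, with $\hat p=-i\hbar\partial_x$. For a positive trace class operator $\rho$ with eigenvalues $e^{-E_0}\ge e^{-E_1}\ge\cdots$, define
$$e^{J(\mu)}=\det(1+e^\mu\rho)=\sum_{N\ge0}Z(N)e^{N\mu}.$$
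For $\rho=(2\cosh\frac{\hat x}2)^{-1/2}(2\cosh\frac{\hat p}2)^{-1}(2\cosh\frac{\hat x}2)^{-1/2}$ and $\hbar=2\pi k$, the coefficient $Z(N)$ is the sphere partition function of ABJM theory [MP]:
$$Z_k(N)=\frac1{N!}\int_{\mathbb R^N}\prod_{i<j}\tanh^2\frac{x_i-x_j}{2k}\ \prod_i\frac{dx_i}{8\pi k\cosh(x_i/2)}.$$
The *Airy conjecture* says that, as $N\to\infty$ with $\hbar$ fixed,
$$Z(N)=e^{A}C^{-1/3}\operatorname{Ai}\big(C^{-1/3}(N-B)\big)\big(1+O(e^{-c\sqrt N})\big).\tag{1}$$
For inverses of quantized mirror curves, (1) is the perturbative part of the topological string/spectral theory conjecture [GHM, CGM].

### Previous results

Fuji, Hirano and Moriyama [FHM] found the Airy function by resumming the genus expansion. Mariño and Putrov [MP] derived (1), with $B$ and $C$, from a formal semiclassical expansion. Hanada et al. [H+] proposed, from numerics and series expansions, that the ABJM constant is
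$$A_{\rm c}(k)=-\frac{\zeta(3)k^2}{8\pi^2}+2\zeta'(-1)+\frac16\log\frac{4\pi}k+\int_0^\infty\Big(\frac1{y\sinh^2y}-\frac1{y^3}+\frac1{3y}\Big)\frac{dy}{e^{ky}-1}.$$
Constants for other models were conjectured case by case [HO, MN, No, GHM]. Recent work in physics includes [R1, R2, R3]. I know of no previous proof of (1).

The best rigorous results I know are the following.

- Kashaev and Mariño [KM] proved the trace class property for many mirror curves and computed the kernels of the three-term operators.
- Laptev, Schimmer and Takhtajan [LST] treated $e^{\hat x}+\zeta e^{-\hat x}+e^{\hat p}+e^{-\hat p}$ and $e^{\hat x}+e^{\hat p}+e^{-m\hat x-n\hat p}$. They proved $CE_n^2=n(1+o(1))$, and that the first Riesz mean is $C\lambda\log^2\lambda+O(\lambda\log\lambda)$. See [Ca] for further Riesz mean bounds.

### Setting

A *profile* is a function $V$ that is real on $\mathbb R$, holomorphic in a strip around $\mathbb R$, and satisfies $V-V^\pm=O(e^{-c|z|})$ there as $\operatorname{Re}z\to\pm\infty$. Here $V^\pm$ are affine, and $V^+$ has the larger slope. Put $V^\circ=\max(V^+,V^-)$.

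Let $\mathcal D=\bigcap_\ell\operatorname{Dom}e^{\ell(\hat w)}$, where $\ell$ runs over real linear forms. It consists of the entire functions that decay faster than any exponential in each horizontal strip. We treat two classes of operators.

**(F) Fermi gases.** Here $\rho=e^{-U(\hat x)/2}e^{-T(\hat p)}e^{-U(\hat x)/2}$, where $U,T$ are profiles with $U^\pm=\pm a_\pm x$, $T^\pm=\pm b_\pm p$ and $a_\pm,b_\pm>0$. Nonzero intercepts can be removed by translating and multiplying $\rho$ by a constant. Put $H^\circ=U^\circ(x)+T^\circ(p)$.

**(M) Mirror curves.** Here $\rho^{-1}$ is the Friedrichs extension from $\mathcal D$ of a finite sum $\sum_m c_me^{m\cdot\hat w}$, with $c_m>0$ and $m\in\mathbb R^2$. The convex hull $\Pi$ of the exponents contains $0$ in its interior. Put $H^\circ=\max(m\cdot w+\log c_m)$, the maximum being over the vertices of $\Pi$.

For large $E$, the area of the polygon $\{H^\circ\le E\}$ is quadratic in $E$. In class (M) we multiply $\rho$ by a constant to remove the linear term. Define $C$ and $B_0$ by
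$$\operatorname{Area}\{H^\circ\le E\}=2\pi\hbar\,(CE^2+B_0).$$

To each corner $\nu$ of this polygon we attach rotated coordinates $(x_\nu,p_\nu)$, a number $b_\nu>0$ and a profile $V_\nu$.

- In (F), two corners have $(x_\nu,p_\nu)=\pm(x,p)$, $b_\nu=b_\pm$ and $V_\nu(x_\nu)=U(x)$. The other two have $(x_\nu,p_\nu)=\pm(-p,x)$, $b_\nu=a_\pm$ and $V_\nu(x_\nu)=T(p)$.
- In (M), corners correspond to edges of $\Pi$. The positive $p_\nu$-axis is the outer normal of the edge, and $\sum_{m\in\text{edge}}c_me^{m\cdot w}=e^{b_\nu p_\nu+V_\nu(x_\nu)}$.

Finally set
$$B=B_0+\frac{\pi^2C}3-\frac1{2\pi\hbar}\sum_\nu\frac1{b_\nu}\int_{\mathbb R}(V_\nu-V_\nu^\circ)\,dx+\hbar B_1,\tag{2}$$
where $B_1=(a_++a_-)(b_++b_-)/(48\pi)$ in (F), and $B_1=-\operatorname{Area}(\Pi)/(24\pi)$ in (M).

### New results

**Theorem 1.** Let $\rho$ be in class (F) or (M), and let $\hbar>0$ be arbitrary. Then $\rho$ is trace class, and there are $A\in\mathbb R$ and $c>0$ such that:

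(a) $J(\mu)=\frac C3\mu^3+B\mu+A+O(e^{-c\mu})$ as $\mu\to+\infty$;

(b) the Airy formula (1) holds;

(c) $CE_n^2+B-\frac{\pi^2}3C=n+\frac12+O(e^{-c\sqrt n})$.

For $b>0$ put $\eta=\hbar b/2$, and define the Fourier multipliers
$$K_b=\eta D\coth(\eta D),\qquad S_b=\frac{\eta D}{\sinh(\eta D)},\qquad D=-i\partial .$$

**Theorem 2.** In class (F),
$$A=\sum_\pm\big(\mathcal A_{b_\pm}(U)+\mathcal A_{a_\pm}(T)\big),\qquad \mathcal A_b(V)=\frac1{4\pi\hbar b}\int_{\mathbb R}\big(V\,K_bV-(V^\circ)^2\big)dx.\tag{3}$$

As far as I know, (3) is new even as a conjecture.

**Corollary 3.**

(i) For every $k>0$, $Z_k(N)$ satisfies (1) with $C=\frac2{\pi^2k}$, $B=\frac1{3k}+\frac k{24}$ and $A=A_{\rm c}(k)$.

(ii) Let $\hbar=2\pi k$, $U=q\log(2\cosh\frac x2)+\alpha x$ and $T=r\log(2\cosh\frac p2)+\beta p$, with $|\alpha|<q/2$ and $|\beta|<r/2$. Then
$$A=\tfrac14\sum_\pm\big[q^2A_{\rm c}(k(r\pm2\beta))+r^2A_{\rm c}(k(q\pm2\alpha))\big].$$
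This includes constants conjectured in [HO, MN, No].

(iii) For local $\mathbb P^2$, where $\rho^{-1}=e^{\hat x}+e^{\hat p}+e^{-\hat x-\hat p}$, the values predicted in [GHM] hold:
$$C=\frac9{4\pi\hbar},\qquad B=\frac\pi{2\hbar}-\frac\hbar{16\pi},\qquad A=\frac{3A_{\rm c}(\hbar/\pi)-A_{\rm c}(3\hbar/\pi)}4.$$

We do not identify the exponentially small terms with enumerative invariants, which is the remaining part of the conjecture of [GHM]. We also do not treat general squashed spheres or longer quivers.

### Method

Our topic is suggested by the work of Pilipović, Prangoski and Vindas [PPV], and our approach resembles theirs in outline. To get a logarithmic Weyl law for an operator of infinite order, they construct the Weyl symbol of a bounded function of it, integrate that symbol, and return to the eigenvalues by a Tauberian argument. Their law is insensitive to bounded multiplicative changes of the symbol.

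Their calculus needs subexponential symbols that gain decay under differentiation, and this fails here. Where they use the heat semigroup, we use the Fermi operator
$$F=e^\mu\rho(1+e^\mu\rho)^{-1}=f(-\log\rho-\mu),\qquad f(t)=(1+e^t)^{-1},$$
and prove a local, quantitative stability estimate for its symbol (Lemma 5). This reduces everything to exactly solvable corners. The picture of a Fermi polygon with corner corrections is from [MP].

## 2. Locality of the Fermi operator

Write $\sigma(Y)$ for the Weyl symbol of $Y$ and $\#$ for the Moyal product. Let $\tau_z$ be the Weyl translations, so that $\tau_z^*\hat w\tau_z=\hat w+z$. The constant $c>0$ may change from line to line. In Sections 2–4, estimates are uniform in $\mu$ and in $0<\hbar\le\hbar_0$, with $\hbar_0$ arbitrary.

We use two standard facts [Z, Chapters 4 and 8].

**(W1)** If $z\mapsto\tau_z^*Y\tau_z$ extends holomorphically to a tube $|\operatorname{Im}z|<\delta$ with norm at most $M$, then $\sigma(Y)$ is holomorphic and $O(M)$ on each smaller tube. This is Beals's estimate combined with Cauchy's inequalities.

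**(W2)** The product $\#$ is continuous on the space $S(1)$ of symbols with all derivatives bounded, and $a\#b=ab+\frac{i\hbar}2\{a,b\}+O_{S(1)}(\hbar^2)$.

Fix $0<\delta\le1$ and $\Lambda>0$. A *system* is a tuple $v=(v_0,\dots,v_d)$ with $v_j=\varphi_j\circ\ell_j$. Here $\ell_j$ is a real linear form of norm one, and $\varphi_j$ is real on $\mathbb R$ and holomorphic on $|\operatorname{Im}s|<\delta$, with $|\varphi_j'|\le\Lambda$ there.

Put $X_j=e^{v_j(\hat w)/2}$. Let $\mathcal L_v$ be the closure of $\{(X_j\phi)_j:\phi\in\mathcal D\}$ in $(L^2)^{d+1}$, and let $P_v$ be the orthogonal projection onto it.

**Lemma 4.** A vector $u$ lies in $\mathcal L_v$ if and only if, for each $\chi\in\mathcal D$, the number $\langle u_j,X_j^{-1}\chi\rangle$ is independent of $j$. If systems with fixed $\ell_j,\delta,\Lambda$ converge pointwise to $v$, their projections converge strongly to $P_v$.

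*Proof.* Necessity is clear. For sufficiency use the Friedrichs mollifier $\Gamma_\epsilon=\int g_\epsilon(z)\tau_z\,dz$, where $g_\epsilon$ is a centred Gaussian approximate identity. Its Weyl symbol is Gaussian, so $e^{\ell(\hat w)}\Gamma_\epsilon e^{\ell'(\hat w)}$ is bounded for all $\ell,\ell'$. Hence $\phi_\epsilon=(X_j^{-1}\Gamma_\epsilon)^*u_j$ lies in $\mathcal D$. By hypothesis it does not depend on $j$. Since $v_j$ is Lipschitz,
$$X_j\phi_\epsilon=\int g_\epsilon(z)\,e^{(v_j(\hat w)-v_j(\hat w-z))/2}\tau_zu_j\,dz\longrightarrow u_j.$$

It follows that $\mathcal L_v^\perp$ is the closed span of the vectors with entry $X_j^{-1}\chi$ in place $j$ and $-X_k^{-1}\chi$ in place $k\ne j$. Under pointwise convergence of systems, the spanning vectors of both $\mathcal L_v$ and $\mathcal L_v^\perp$ converge, by dominated convergence. This gives strong convergence of the projections. ∎

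**Lemma 5.** The following hold, with $\gamma>0$ and all other constants depending only on $d,\delta,\Lambda,\hbar_0$.

(a) $\sigma(P_v)$ is holomorphic and bounded in a tube around $\mathbb R^2$.

(b) If $v$ and $\tilde v$ have the same forms $\ell_j$, then
$$|\sigma(P_v-P_{\tilde v})(w)|\lesssim d_w(v,\tilde v):=\max_j\sup_{|\operatorname{Im}z|<\delta}e^{-\gamma|z-w|}|v_j(z)-\tilde v_j(z)|.$$
If $v-\tilde v$ and its gradient vanish at $w$, the bound improves by a factor $\hbar^2$.

(c) Let $v|_I$ be a nonempty subsystem. Suppose that $v_j(w)\le\max_{i\in I}v_i(w)-\Theta$ for all $j\notin I$, where $\Theta\ge0$. Then
$$|\sigma(P_v-P_{v|_I}\oplus0)(w)|\lesssim e^{-c\Theta}.$$

*Proof.* Suppose first that all the functions $\varphi_j$ are bounded.

For (a) we use complex translations, in the manner of Combes and Thomas. Put $X_j(z)=e^{v_j(\hat w+z)/2}$ and $Q(z)=\sum X_j(z)^2$. For real $z$, the entries of $\tau_z^*P_v\tau_z$ are
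$$X_j(z)Q(z)^{-1}X_k(z).\tag{4}$$
If $|\operatorname{Im}z|<\min(\delta,1/\Lambda)$, the normal operators $X_j(z)^2$ have spectrum in the sector $|\arg|\le1$. So $\operatorname{Re}Q\ge Y/2$, where $Y=\sum|X_j(z)|^2$. Thus $\|Y^{1/2}Q^{-1}Y^{1/2}\|\le2$, and (4) has norm at most $2$. Now apply (W1).

For (b), differentiate along the segment from $v$ to $\tilde v$:
$$\dot P=(1-P)GP+PG(1-P),\qquad G=\tfrac12\operatorname{diag}(\tilde v_j-v_j)(\hat w).$$
It suffices to bound $(a\#g\#b)(w)$, where $g=\tilde v_j-v_j$ and $a,b$ are bounded and holomorphic in a fixed tube.

Write $g=\sum_{k\in\mathbb Z^2}g_k$, using a lattice partition of unity centred at the points $w+k$. Put $\lambda_k(z)=2\gamma\,k\cdot(z-w)/|k|$ and $\lambda_0=0$. By Cauchy's inequalities, each $S(1)$ seminorm of $e^{-\lambda_k}g_k$ is $O(d_w(v,\tilde v)e^{-\gamma|k|})$. Moreover, for small $\gamma$,
$$a\#g_k\#b=e^{\lambda_k}\big[a(\cdot+i\zeta_k)\#(e^{-\lambda_k}g_k)\#b(\cdot-i\zeta_k)\big],\qquad\zeta_k=\tfrac\hbar2(\partial_p\lambda_k,-\partial_x\lambda_k).$$
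Indeed, this identity follows from the definition of $\#$ when the exponent is imaginary, and both sides are analytic in the exponent.

Evaluate at $w$, use (W2), and sum over $k$. This gives the first bound. The terms of order $\hbar^0$ and $\hbar^1$ involve $g$ only through $g(w)$ and $\nabla g(w)$, which gives the improvement.

For a general system put $s_j=\ell_j(w)$, and define a bounded system $v^R$ by
$$\varphi_j^R(s)=\varphi_j(s_j)+\int_{s_j}^s\frac{\varphi_j'(t)\,dt}{1+e^{-R}\cosh(t-s_j)}.$$
It has the same $\delta$ and $\Lambda$, and
$$|v_j^R-v_j(w)|\lesssim1+R,\qquad d_w(v,v^R)\lesssim e^{-cR}.$$
This operation preserves agreement of values and gradients at $w$. Let $R\to\infty$. Lemma 4 and Montel's theorem give (a) and (b) in general.

For (c), subtract one constant from all the $v_j$ so that $\max_Iv_i(w)=0$. This does not change the projections. By (b), passing to $v^R$ costs $O(e^{-cR})$.

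For $v^R$ and $v^R|_I$, the operators $X_j(z)$ and $Q(z)^{-1}$ have norm $O(e^{MR})$ for a fixed $M$. For $j\notin I$ we have $\|X_j(z)\|\lesssim e^{MR-\Theta/2}$. By (4) and the resolvent identity, the two translated projections differ in norm by $O(e^{M'R-\Theta/2})$. Take $R$ to be a small multiple of $\Theta$, and apply (W1). ∎

We use the systems
$$\text{(F)}\quad v=(\mu-U(x),\,T(p)),\qquad\qquad\text{(M)}\quad v=\big(\mu,\,(m\cdot w+\log c_m)_m\big).$$
In both cases $\mathcal L_v$ is the graph of a closed operator $Y$ with $Y^*Y=e^{-\mu}\rho^{-1}$. Hence
$$(P_v)_{00}=(1+Y^*Y)^{-1}=F.$$
Since $\max_{j\ne0}v_j-v_0=H^\circ-\mu+O(1)$, Lemma 5(c), with $I=\{0\}$ or its complement, gives
$$\sigma(F)=\mathbf 1_{\{H^\circ<\mu\}}+O(e^{-c|H^\circ-\mu|}).\tag{5}$$
By Lemma 5(a) and interpolation, $\sigma(F)$ is a Schwartz function. So $F$ is trace class. So is $\rho$, because $1$ is not an eigenvalue of $F$. Moreover
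$$J'(\mu)=\operatorname{Tr}F=\frac1{2\pi\hbar}\int\sigma(F)\,dw.\tag{6}$$

## 3. Exact solution at a corner

Let $V$ be a profile, let $b>0$, and let $W=\kappa(D)V$, where $\kappa(D)$ is $K_b$ or $S_b$. The Fourier transform of $W-V$ is $\xi^{-2}(1-\kappa(\xi))\widehat{V''}(\xi)$. It is holomorphic and exponentially decaying in a strip. So $W-V$ is holomorphic and $O(\hbar^2e^{-c|z|})$ in a strip. Evaluating the transform at $\xi=0$ gives
$$\int(K_bV-V)=-\frac{\hbar^2b^2}{12}\int V'',\qquad\int(S_bV-V)=\frac{\hbar^2b^2}{24}\int V''.\tag{7}$$

The next lemma extends the quantum dilogarithm conjugation used in [KM] to arbitrary profiles.

**Lemma 6.** Consider one of the following model systems:

1. $v=(\mu-V(x),\,bp)$, with $W=K_bV$;
2. $v=(\mu-bp,\,V(x))$, with $W=S_bV$;
3. $v=(\mu,(\alpha_jx+bp+\log c_j)_j)$, with $e^V=\sum c_je^{\alpha_jx}$ and $W=S_bV$.

Let $\psi$ be a real primitive of $-W/(\hbar b)$. Then
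$$(P_v)_{00}=e^{i\psi(\hat x)}f(b\hat p-\mu)e^{-i\psi(\hat x)}.$$
With $t=bp-\mu$, its symbol is $f(t+V^\circ(x))+\Delta(x,t)$, where $\Delta$ does not depend on $\mu$ and
$$|\Delta|\lesssim e^{-c(|x|+|t|)},\qquad\int\Delta\,dt=V^\circ-W,\qquad\int t\Delta\,dt=\tfrac12\big(W^2-(V^\circ)^2\big).\tag{8}$$

*Proof.* Let $\mathcal D_\eta$ be the space of functions that are continuous on $-\eta\le\operatorname{Im}z\le0$, holomorphic inside, and decay there faster than any exponential. Note that $e^{b\hat p/2}\phi=\phi(\cdot-i\eta)$. In cases 1 and 2 respectively, $\mathcal L_v$ is the closure of the set of vectors
$$\big(e^{(\mu-V)/2}\phi,\ \phi(\cdot-i\eta)\big),\qquad\big(e^{\mu/2}\phi,\ e^{V/2}\phi(\cdot-i\eta)\big),\qquad\phi\in\mathcal D_\eta.$$
Indeed, these sets contain the defining vectors, and they lie in $\mathcal L_v$ by Lemma 4 and Cauchy's theorem.

In case 3, $\sum_{j\ne0}|X_j\phi|^2=e^V|\phi(\cdot-i\eta)|^2$. So its subspace is the image of that of case 2 under an isometry acting only on the second component, and the two cases have the same $(P_v)_{00}$.

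The function $S_bV$ is holomorphic, with linear growth, on a strip wider than $|\operatorname{Im}z|\le\eta$. Comparing multipliers gives
$$\frac1{2\eta}\int_{-\eta}^\eta S_bV(x+iy)\,dy=V(x),\qquad\operatorname{Re}S_bV(x+i\eta)=K_bV(x).$$
Hence $h(z)=-\frac i{2\eta}\int_0^zS_bV$ satisfies $\operatorname{Re}h(x)=0$ and $\operatorname{Re}h(x\pm i\eta)=\pm V(x)/2$. Also $\operatorname{Re}h=O(1+|z|)$ on the strip.

Multiply $\phi$ by $e^{h(z+i\eta)}$ in case 1, and by $e^{h(z)}$ in case 2. These maps are bijections of $\mathcal D_\eta$. They show that $\mathcal L_v$ is the image of the graph of $e^{(b\hat p-\mu)/2}$ under a diagonal unitary. The first entry of this unitary is $e^{i\psi}$, up to a constant phase. This proves the operator formula.

Next, $f(t)=\frac12+\frac i2\,\mathrm{p.v.}\!\int e^{ist}(\sinh\pi s)^{-1}ds$. The operator $e^{i\psi}e^{isb\hat p}e^{-i\psi}$ has Weyl symbol $e^{is(bp+W(x))+ir(x,s)}$, where
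$$r(x,s)=\frac1{2\eta}\int_{-\eta s}^{\eta s}\big(W(x+y)-W(x)\big)dy=O\big(|s|^3e^{-c|x|+c\eta|s|}\big).$$
Therefore
$$\sigma((P_v)_{00})-f(t+W(x))=\frac i2\int\frac{e^{ir(x,s)}-1}{\sinh\pi s}\,e^{is(t+W(x))}ds.\tag{9}$$
Choosing $c$ with $c\eta<1$, we get $\Delta=O(e^{-c|x|})$. As in (5), Lemma 5(c) gives $\Delta=O(e^{-c|t+V^\circ(x)|})$. Together these prove the bound in (8).

For fixed $x$, the quotient in (9) is a Schwartz function of $s$, and it is $O(s^2)$ at $0$. So the zeroth and first $t$-moments of (9) vanish. The moments of $f(t+W)-f(t+V^\circ)$ are those stated in (8). ∎

## 4. Proof of Theorem 1(a)

Each corner has a model system in the coordinates $(x_\nu,p_\nu)$; rotations are implemented by metaplectic unitaries. In (F), replace the profile that depends on $p_\nu$ by its asymptote $b_\nu p_\nu$. In (M), delete the exponents that are not on the edge. Let $F_\nu$, $W_\nu$, $\psi_\nu$ and $\Delta_\nu$ be the operator and functions given by Lemma 6.

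Number the positive $p_\nu$-axes clockwise. Consecutive ones make an angle less than $\pi$. Their bisectors cut the plane into sectors $\Omega_\nu$. Let $\Omega'_\nu$ be a slightly wider closed sector, and for a small fixed $\epsilon>0$ put
$$\Omega_\nu^*=\Omega_\nu'\cup\{|w|\le\epsilon\mu\},\qquad\mathcal E(w)=e^{-c(\mu+|w|)}.$$

**Proposition 7.** For $\mu\ge0$, we have $\sigma(F-F_\nu)=O(\mathcal E)$ on $\Omega_\nu^*$. On all of $\mathbb R^2$,
$$\sigma(F)=f(H^\circ-\mu)+\sum_\nu\Delta_\nu(x_\nu,b_\nu p_\nu-\mu)+O(\mathcal E).\tag{10}$$

*Proof.* On the disc $|w|\le\epsilon\mu$, the functions $\sigma(F)$, $\sigma(F_\nu)$ and $f(H^\circ-\mu)$ are $1+O(\mathcal E)$, and each $\Delta_\nu$ is $O(\mathcal E)$. This follows from (5) and (8). Outside the disc it suffices to obtain errors $O(e^{-c|w|})$ for large $|w|$.

Let $w\in\Omega_\nu'$. In (F) we have $p_\nu\ge c|w|$. So the $d_w$-distance between the system and its model is $O(e^{-c|w|})$, and Lemma 5(b) applies. In (M), each deleted exponent $m$ satisfies $m\cdot w\le\max_{m'\in\text{edge}}m'\cdot w-c|w|$, and Lemma 5(c) applies. This proves the first claim.

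For large $w\in\Omega_\nu$ we have $H^\circ=b_\nu p_\nu+V_\nu^\circ(x_\nu)$. Each term $\Delta_{\nu'}$ with $\nu'\ne\nu$ decays exponentially away from a point of the positive $p_{\nu'}$-axis, so it is $O(e^{-c|w|})$. This proves (10). ∎

The probability density $-f'$ has mean $0$ and variance $\pi^2/3$. Hence
$$\frac1{2\pi\hbar}\int f(H^\circ-\mu)\,dw=C\mu^2+B_0+\frac{\pi^2C}3+O(\hbar^{-1}e^{-c\mu}).$$
By (8), corner $\nu$ contributes $(2\pi\hbar b_\nu)^{-1}\int(V_\nu^\circ-W_\nu)$ to (6). Now apply (7). In (F), $\int U''=a_++a_-$ and $\int T''=b_++b_-$. In (M), $\int V_\nu''$ is the length of the edge, so $\sum b_\nu\int V_\nu''=2\operatorname{Area}(\Pi)$.

We obtain, with $B$ as in (2),
$$J'(\mu)=C\mu^2+B+O(\hbar^{-1}e^{-c\mu}).\tag{11}$$
Integration gives Theorem 1(a), with error $O(\hbar^{-1}e^{-c\mu})$. ∎

## 5. Proof of Theorem 2

As in deformation proofs of the strong Szegő theorem, we compute the variation of the constant and then fix it in a limit. Let $R(U,T,\hbar)$ be $A$ minus the sum in (3). Put
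$$a^*=a_+^{-1}+a_-^{-1},\qquad b^*=b_+^{-1}+b_-^{-1},\qquad L(t)=\log(1+e^t).$$
We use the elementary expansions
$$\int_0^\infty L(\mu-E)\,dE=\frac{\mu^2}2+\frac{\pi^2}6+O(e^{-\mu}),\qquad\int L(\mu-H^\circ)\,dw=a^*b^*\Big(\frac{\mu^3+\pi^2\mu}6+O(e^{-\mu})\Big).\tag{12}$$
The last bracket depends only on $\mu$.

**Step 1: $R$ does not depend on $U$.** Move $U$ along a segment between two admissible profiles, and denote the derivative by a dot. All preceding estimates are uniform along the segment. Differentiating $\log\det(1+e^\mu e^{-T/2}e^{-U}e^{-T/2})$ gives
$$2\pi\hbar\,\dot J=-2\pi\hbar\operatorname{Tr}(\dot UF)=-\int\dot U(x)\,\sigma(F)\,dw.$$
Insert (10). Each resulting term is a polynomial in $\mu$ plus $O(e^{-c\mu})$. Their constant terms are as follows.

- The term $-\int\dot U^\circ f(H^\circ-\mu)$ is the derivative of the second integral in (12). It contributes $0$.
- Since $\int f(H^\circ-\mu)\,dp=b^*L(\mu-U^\circ)$, the term $-\int(\dot U-\dot U^\circ)f(H^\circ-\mu)$ contributes $b^*\int(\dot U-\dot U^\circ)U^\circ$.
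- By (8), the corners with $p_\nu=\pm p$ contribute $b_\pm^{-1}\int\dot U(K_{b_\pm}U-U^\circ)$.
- At the corners with $p_\nu=\pm x$, we may replace $\dot U$ by $\dot a_\pm p_\nu=\dot a_\pm(t+\mu)/a_\pm$. By (8), they contribute $\frac{\dot a_\pm}{2a_\pm^2}\int\big((T^\circ)^2-(S_{a_\pm}T)^2\big)$.

Integrating along the segment and comparing constant terms, we get
$$2\pi\hbar\dot A=\sum_\pm\frac1{b_\pm}\int\big(\dot UK_{b_\pm}U-\dot U^\circ U^\circ\big)+\sum_\pm\frac{\dot a_\pm}{2a_\pm^2}\int\big((T^\circ)^2-(S_{a_\pm}T)^2\big).\tag{13}$$

Write $K_b=1-\frac{\eta^2}3\partial^2+\partial^2m(D)\partial^2$, with $m$ smooth and even. Since the asymptotes of $U$ and $\dot U$ pass through the origin,
$$\int(\dot UK_bU-UK_b\dot U)=-\tfrac{\eta^2}3\big[\dot UU'-U\dot U'\big]_{-\infty}^\infty=0.$$
So the first sum in (13) is the derivative of $2\pi\hbar\sum\mathcal A_{b_\pm}(U)$.

Next, $\partial_a(K_a/a)=-S_a^2/a^2$. For the Schwartz function $g=S_aT-T$ we have
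$$\int\big(TS_a^2T-(S_aT)^2\big)=\int(TS_ag-gS_aT)=0.$$
So the second sum in (13) is the derivative of $2\pi\hbar\sum\mathcal A_{a_\pm}(T)$. Thus $\dot R=0$.

**Step 2: $R$ does not depend on $\hbar$.** A dilation gives $R(U(\lambda\,\cdot),T,\hbar)=R(U,T,\lambda\hbar)$ for $\lambda>0$. Apply Step 1.

**Step 3: $R\to0$ as $\hbar\to0$.** Put $H=U(x)+T(p)$. For an affine system $(v_0,v_1)$, the space $\mathcal L_v$ is the graph of a unimodular multiple of $e^{(v_1-v_0)(\hat w)/2}$. So $(P_v)_{00}$ has symbol $f(v_1-v_0)$.

Compare our system with its affine tangent at $w$. By the second part of Lemma 5(b) and by (5), for all real $\mu$,
$$|\sigma(F)-f(H-\mu)|\lesssim\min(\hbar^2,e^{-c|H-\mu|})\le\hbar^{3/2}e^{-c|H-\mu|/4}.$$
Let $J_{\rm cl}=(2\pi\hbar)^{-1}\int L(\mu-H)\,dw$. Integrating (6) from $-\infty$ gives
$$|J-J_{\rm cl}|\lesssim\hbar^{1/2}\mu^2\qquad(\mu\ge1).\tag{14}$$

The mixed difference
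$$L(\mu-U-T)-L(\mu-U-T^\circ)-L(\mu-U^\circ-T)+L(\mu-U^\circ-T^\circ)$$
is $O(|U-U^\circ||T-T^\circ|e^{-|H^\circ-\mu|})$, so its integral is $O(e^{-c\mu})$. By (12),
$$\int\big[L(\mu-U-T^\circ)-L(\mu-H^\circ)\big]dw=\frac{b^*}2\int\big[(\mu-U)^2-(\mu-U^\circ)^2\big]dx+O(e^{-c\mu}),$$
and likewise with the roles of $U$ and $T$ exchanged. Hence
$$J_{\rm cl}=\tfrac C3\mu^3+(B-\hbar B_1)\mu+A_{\rm cl}+O(\hbar^{-1}e^{-c\mu}),$$
where $A_{\rm cl}$ is the sum in (3) with each $K$ replaced by $1$.

Take $\mu=\hbar^{-1/8}$, and use (14) and the uniform form of Theorem 1(a). We find $A-A_{\rm cl}\to0$. Since $K_bV-V=O(\hbar^2e^{-c|x|})$, the sum in (3) is $A_{\rm cl}+O(\hbar)$. Thus $R\to0$, and $R=0$ by Step 2. ∎

## 6. Proof of Theorem 1(b)

Let $\mathcal P(\mu)=\frac C3\mu^3+B\mu+A$. For $\operatorname{Re}z\ge0$ we have $|\log(1+z)|\le2\log(1+|z|)$. So $J-\mathcal P$ is holomorphic and $O(\mu^3)$ on the unit disc around a large real $\mu$. It is $O(e^{-c\mu})$ on the real diameter. The two-constants theorem on each half-disc gives
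$$(J-\mathcal P)(\mu+i\theta)=O(e^{-c\mu}),\qquad|\theta|\le\tfrac12.$$

Choose $\mu>0$ with $C\mu^2=N-B$ in Cauchy's formula
$$Z(N)=\frac1{2\pi}\int_{-\pi}^\pi e^{J(\mu+i\theta)-N(\mu+i\theta)}d\theta.$$
We have $\operatorname{Re}\mathcal P(\mu+i\theta)=\mathcal P(\mu)-C\mu\theta^2$. Also $\prod_n|1+e^{\mu+i\theta-E_n}|$ decreases in $|\theta|\in[0,\pi]$. So we may restrict to $|\theta|\le\frac12$, replace $J$ by $\mathcal P$, and extend the integral to $\mathbb R$. The total error is $O(e^{\mathcal P(\mu)-N\mu-c\mu})$.

The resulting integral is $e^AC^{-1/3}\operatorname{Ai}(C^{-1/3}(N-B))$, which has size $\asymp\mu^{-1/2}e^{\mathcal P(\mu)-N\mu}$. Since $\mu\asymp\sqrt N$, this proves (1). ∎

## 7. Proof of Theorem 1(c)

Fix $\hbar$ and take $\mu=E$ large. We glue the corner solutions into quasimodes. A Tauberian positivity argument then shows that they account for all large eigenvalues, and it fixes their numbering.

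**Corner solutions.** In the $x_\nu$-representation put
$$\Psi_\nu=b_\nu^{-1/2}\exp\big(i\psi_\nu(x_\nu)+iEs_\nu/\hbar\big),\qquad s_\nu=x_\nu/b_\nu.$$
By Lemma 6, $F_\nu\Psi_\nu=\frac12\Psi_\nu$ in $\mathcal S'$. Define $\Psi_\nu^\pm$ by replacing $\psi_\nu$ with the polynomial of degree at most two to which it is exponentially close at $\pm\infty$.

Let $\phi_w=\tau_w\phi_0$ be the coherent states of $\hat x^2+\hat p^2$, and put $\mathcal B\Psi(w)=\langle\Psi,\phi_w\rangle$. Then
$$|\mathcal B\Psi_\nu|\lesssim e^{-c|b_\nu p_\nu+W_\nu(x_\nu)-E|},\qquad|\mathcal B(\Psi_\nu-\Psi_\nu^\pm)|\lesssim e^{-c|x_\nu|}\quad(\pm x_\nu\ge0).\tag{15}$$
The second bound is immediate. For the first, shift the integration variable $y$ by $i\epsilon'$, with $\epsilon'$ small and of suitable sign, and use $\operatorname{Im}\psi_\nu(y+i\epsilon')=\epsilon'\psi_\nu'(x_\nu)+O(1+|y-x_\nu|)$.

**Monodromy.** The side between corners $\nu$ and $\nu+1$ lies on the line $L_\nu=E$, where
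$$L_\nu=b_\nu p_\nu+V_\nu^+(x_\nu)=b_{\nu+1}p_{\nu+1}+V_{\nu+1}^-(x_{\nu+1}).$$
Both $\Psi_\nu^+$ and $\Psi_{\nu+1}^-$ solve $(L_\nu(\hat w)-E)\Psi=0$. The solution space in $\mathcal S'$ is one-dimensional, so $\Psi_\nu^+=\gamma_\nu(E)\Psi_{\nu+1}^-$.

Both $s_\nu$ and $s_{\nu+1}$ increase at unit speed along the Hamiltonian flow of $L_\nu$. Hence $s_\nu-s_{\nu+1}$ is an affine function of $L_\nu$. Differentiation in $E$ gives
$$\gamma_\nu'/\gamma_\nu=\tfrac i\hbar\,(s_\nu-s_{\nu+1})\big|_{L_\nu=E}.$$
So $|\gamma_\nu|$ is constant. It equals $1$, because both families satisfy Plancherel's identity $\int|\langle\Psi,\phi\rangle|^2dE=2\pi\hbar\|\phi\|^2$.

Let $w_\nu$ be the vertices of $\{H^\circ\le E\}$. Evaluating at $w_{\nu+1}$ and reindexing,
$$\sum_\nu(s_\nu-s_{\nu+1})\big|_{L_\nu=E}=\sum_\nu\big(s_\nu(w_{\nu+1})-s_\nu(w_\nu)\big)=\sum_\nu\frac{|w_{\nu+1}-w_\nu|}{|\nabla L_\nu|}.$$
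This is the derivative of the area, namely $4\pi\hbar CE$. Therefore, for some real constant $\theta$,
$$\prod_\nu\gamma_\nu(E)=\exp\big(2\pi i(CE^2+\theta-\tfrac12)\big).$$

**Gluing.** For large integers $k$, define $e_k>0$ by $Ce_k^2+\theta=k+\frac12$. At $E=e_k$ we can multiply the $\Psi_\nu$ by constant phases so that all $\gamma_\nu=1$. Define $G=\mathcal B\Psi_\nu$ on $\Omega_\nu$. By (15), $G$ is bounded and square integrable, and
$$G=\mathcal B\Psi_\nu+O(\mathcal E)\quad\text{on }\Omega_\nu^*.$$
Here we use the first bound of (15) on the disc, and the second where neighbouring sectors overlap. Also $\|G\|_{L^2}\ge c$, because $|\mathcal B\Psi_\nu|$ is a fixed nonzero function of $(x_\nu,b_\nu p_\nu-E)$.

Put $u=(2\pi\hbar)^{-1}\int G(w)\phi_w\,dw$ and $k_Y(w,w')=\langle Y\phi_{w'},\phi_w\rangle$. Then
$$\mathcal B(Yu)(w)=\frac1{2\pi\hbar}\int k_Y(w,w')G(w')\,dw'.$$
The same formula holds with $\Psi_\nu$ and $\mathcal B\Psi_\nu$ in place of $u$ and $G$. With $\omega$ the symplectic form,
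$$|k_Y(w,w')|=\frac1{\pi\hbar}\Big|\int\sigma(Y)(z)\,e^{-|z-(w+w')/2|^2/\hbar}\,e^{i\omega(z,w-w')/\hbar}dz\Big|.$$
Lemma 5(a) and a contour shift give $|k_Y|\lesssim e^{-c|w-w'|}$ for $Y=1,F,F_\nu$.

If $w\in\Omega_\nu$, then $\Omega_\nu^*$ contains a disc of radius $c(E+|w|)$ centred at $w$. For $w'$ in this disc, Proposition 7 gives $k_{F-F_\nu}(w,w')=O(\mathcal E(w))$. The integrals over the complement of the disc are $O(\mathcal E(w))$. So we may replace $G$ by $\mathcal B\Psi_\nu$ and $F$ by $F_\nu$, and we get
$$\mathcal Bu=G+O(\mathcal E),\qquad\mathcal B(Fu)=\tfrac12G+O(\mathcal E).$$
Thus $\|u\|\ge c$ and $\|(F-\frac12)u\|\lesssim e^{-cE}$.

The eigenvalues of $F$ are $f(E_n-E)$. So one of the $E_n$, call it $\tilde e_k$, equals $e_k+O(e^{-ce_k})$. Since $e_{k+1}-e_k\asymp1/e_k$, the $\tilde e_k$ are strictly increasing for $k\ge k_0$, with $k_0$ large.

**Counting.** As $\mu\to\infty$,
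$$\begin{aligned}\sum_{k\ge k_0}f(\tilde e_k-\mu)&=\int\big(\lfloor CE^2+\theta+\tfrac12\rfloor-k_0\big)\big(-f'(E-\mu)\big)dE+o(1)\\&=C\mu^2+\tfrac{\pi^2}3C+\theta-k_0+o(1).\end{aligned}$$
In the last step, the sawtooth $\lfloor y+\frac12\rfloor-y$ has a bounded primitive, so integration by parts shows that it contributes $O(1/\mu)$.

Let $r\le\infty$ be the number of remaining eigenvalues, counted with multiplicity. By monotone convergence, their contribution to $J'(\mu)=\sum f(E_n-\mu)$ tends to $r$. Comparison with (11) shows that $r<\infty$ and
$$B-\tfrac{\pi^2}3C=\theta-k_0+r.$$
For large $k$ we therefore have $\tilde e_k=E_n$ with $n=k-k_0+r$, and $Ce_k^2+B-\frac{\pi^2}3C=n+\frac12$. This proves (c). ∎

## 8. Proof of Corollary 3

Let $V$ be a profile with zero intercepts and with $V''$ even. Put $u(\xi)=\int V''e^{-ix\xi}dx$. We claim that
$$\mathcal A_b(V)=\frac1{16\pi^2}\,\mathrm{f.p.}\!\int_{\mathbb R}\coth\Big(\frac{\hbar b\xi}2\Big)\frac{u(\xi)^2}{\xi^3}\,d\xi,\tag{16}$$
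where f.p. is Hadamard's finite part.

By parity, adding a linear function to $V$ does not change $\mathcal A_b(V)$. So we may assume $V^\circ=u(0)|x|/2$, whose transform is $-u(0)\,\mathrm{f.p.}\,\xi^{-2}$. The functions $g_1=V-V^\circ$ and $g_2=K_bV-V^\circ$ have transforms $(u(0)-u)/\xi^2$ and $(u(0)-\eta\xi\coth(\eta\xi)u)/\xi^2$. Apply Parseval's formula to $g_1g_2+V^\circ(g_1+g_2)$, and use $\mathrm{f.p.}\!\int\xi^{-4}d\xi=0$. This gives (16).

Next,
$$A_{\rm c}(k)=\frac14\,\mathrm{f.p.}\!\int_{\mathbb R}\frac{\coth(ky/2)}{y\sinh^2y}\,dy.\tag{17}$$
To see this, insert a factor $|y|^s$, write $\coth(ky/2)=1+2/(e^{ky}-1)$ for $y>0$, and continue analytically to $s=0$. The right side becomes the convergent integral in the definition of $A_{\rm c}$, plus
$$\lim_{s\to0}\Big[k^{2-s}\Gamma(s-2)\zeta(s-2)+\Gamma(s)\big(2^{1-s}\zeta(s-1)-\tfrac13k^{-s}\zeta(s)\big)\Big].$$
This limit equals $-\frac{\zeta(3)k^2}{8\pi^2}+2\zeta'(-1)+\frac16\log\frac{4\pi}k$, as required.

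**Parts (i) and (ii).** For $U$ as in (ii), $u=q\pi\xi/\sinh\pi\xi$. So (16) and (17) give $\mathcal A_b(U)=\frac{q^2}4A_{\rm c}(2kb)$, and similarly for $T$. Since $a_\pm=q/2\pm\alpha$ and $b_\pm=r/2\pm\beta$, Theorem 2 gives (ii).

For (i), take $q=r=1$ and $\alpha=\beta=0$. The area is $8E^2$, and $\int(U-U^\circ)=\pi^2/6$. Now (2) gives the stated $C$ and $B$.

**Part (iii).** Here $\operatorname{Area}\{H^\circ\le E\}=9E^2/2$ and $\operatorname{Area}(\Pi)=3/2$. Each of the three corners has $b_\nu^{-1}\int(V_\nu-V_\nu^\circ)=\pi^2/6$. This gives $C$ and $B$.

Put $\mathsf b^2=3\hbar/(2\pi)$. By the factorization of three-term operators in [KM, §2], $\rho$ is unitarily equivalent to the operator of class (F) with Planck constant $1$ and
$$e^{-U(x)}=\Big|\frac{e^{\pi\mathsf bx/3}}{\Phi_{\mathsf b}(x-i\mathsf b/3)}\Big|^2,\qquad T(p)=\log\Big(2\cosh\frac{\mathsf bp}2\Big)+\frac{\mathsf bp}6.$$
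Here $\log\Phi_{\mathsf b}(z)=\int_{\mathbb R+i0}\frac{e^{-2izt}\,dt}{4t\sinh(\mathsf bt)\sinh(t/\mathsf b)}$ defines Faddeev's quantum dilogarithm. Thus $a_\pm=2\pi\mathsf b/3$, $b_+=2\mathsf b/3$, $b_-=\mathsf b/3$, and
$$\widehat{U''}=\frac{\pi\xi\sinh(\mathsf b\xi/3)}{\sinh(\mathsf b\xi/2)\sinh(\xi/(2\mathsf b))},\qquad\widehat{T''}=\frac{\pi\xi}{\sinh(\pi\xi/\mathsf b)}.$$
By (16) and (17), $\sum\mathcal A_{a_\pm}(T)=\frac12A_{\rm c}(\hbar/\pi)$. The identity
$$(\coth y+\coth2y)\frac{\sinh^22y}{\sinh^23y}=\coth y-\coth3y,$$
with $y=\mathsf b\xi/6$, gives $\sum\mathcal A_{b_\pm}(U)=\frac14\big(A_{\rm c}(\hbar/\pi)-A_{\rm c}(3\hbar/\pi)\big)$. Adding the two sums proves (iii). ∎
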